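# Smooth swirl-free Euler flows blow up in dimension eleven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the incompressible Euler equations in $\mathbb R^d$ for swirl-free flows invariant under $O(2)\times O(d-2)$, with smooth, compactly supported vorticity of one sign. All such flows are global if $d\le10$. For every $d\ge 11$, some of them blow up in finite time. In the blow-up solutions a bundle of vortex membranes $S^1\times S^{d-3}$ forms a shrinking Hill vortex, which carries a fixed amount of energy to infinity in finite time.

## 1. The result

Write $\mathbb R^d=\mathbb R^2\times\mathbb R^{n+1}$ with $n=d-3\ge1$, and let $r,z$ be the radii in the two factors. A *bi-rotational flow without swirl* is a solution $u=u^r(t,r,z)e_r+u^z(t,r,z)e_z$ of the incompressible Euler equations. Put
$$\omega=\partial_zu^r-\partial_ru^z,\qquad q=\frac{\omega}{rz^n}.$$
The Euler equations then reduce to $q_t+u\cdot\nabla q=0$.

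Call $q_0$ *admissible* if it is a smooth function of $(r^2,z)$ with compact support in $\{r\ge0,\ z>0\}$. Then the vorticity 2-form is in $C_c^\infty(\mathbb R^d)$ and $u_0\in H^\infty(\mathbb R^d)$.

**Theorem.**

**(a)** *If $4\le d\le10$, every admissible $q_0$ of one sign generates a global smooth solution.*

**(b)** *If $d\ge11$, there are admissible $q_0\ge0$ whose solutions blow up at a finite time $T$, with*
$$\|u(t)\|_\infty\asymp(T-t)^{-\frac{d-3}{d-10}},\qquad \|\omega(t)\|_\infty\gtrsim(T-t)^{-\frac{4(d-3)}{d-10}}.$$
*Moreover, there are $R(t)\asymp(T-t)^{-7/(d-10)}$ and $a(t)\asymp R^{-3n/7}$ such that $(a^2R^n)^{-1}u(t,a\rho,R+ax)$ converges, locally uniformly in $(\rho,x)$, to the velocity of Hill's spherical vortex. The kinetic energy in $\{z>R(t)/2\}$ stays bounded below as $t\to T$.*

### Previous results

Khesin [1] treats vorticity in any dimension as a transported 2-form. By localizing the Biot–Savart integral, he finds that codimension-two vortex membranes move by skew-mean-curvature flow. Our vorticity is a superposition of the membranes $S^1(r)\times S^n(z)$. Khesin and Yang [2] showed that the skew-mean-curvature flow of such a membrane blows up for $d\ge5$. Whether smooth bi-rotational Euler flows can blow up remained open; see the discussion in [4].

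The best known results for bi-rotational flows are the following.

- Global regularity, with no sign condition, was proved for $d=4$ by Choi, Jeong and Lim [3], and for $d\le6$ by Egamberganov and Lim [5].
- Jeong and Lim [4] proved that the support of a patch becomes unbounded, in finite or infinite time, with no rate.

In the related axisymmetric swirl-free class, global regularity holds for $d\le6$ when the relative vorticity is bounded [6]. Blow-up is known there for Hölder continuous vorticity [7, 8]. Del Pino, Juneman, Musso and Wei [9] constructed global patches in $\mathbb R^3$ whose vorticity grows like $t^{4/3}$. Smooth Euler blow-up in $\mathbb R^3$ was announced in 2026 [10, 11], but not for swirl-free flows.

Part (b) gives the first blow-up for bi-rotational flows. To my knowledge it is also the first blow-up from smooth finite-energy data in any swirl-free class. Part (a) raises the known regularity range for our class from $6$ to $10$, and shows that the dimension in (b) is sharp. We do not settle sign-changing data for $7\le d\le10$, or the axisymmetric problem.

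### Method

We localize the Biot–Savart integral along the large sphere $S^n$. The transverse problem is then three-dimensional Euler, in which we place Hill's vortex. A vortex of radius $a$ at $z=R$ has speed of order $a^2R^n$ and energy of order $a^7R^{3n}$. Constant energy gives $\dot R\sim R^{n/7}$, which blows up when $n>7$. The vortex must shed volume as it travels, as in the eroding dipole scenario of Childress, Gilbert and Valiant [12].

The linear analysis starts from the mode equations of Moffatt and Moore [13] and uses an exponential weight, as in [14, 9]. The functional in Section 8 is a weighted version of the familiar stability functional for patches [15]. The use of energy to bound the velocity in (a) follows [16, 6].

## 2. Global regularity for $d\le10$

An $H^\infty$ solution exists locally, is unique, and continues as long as its vorticity is bounded [17]. It keeps its symmetry, and $q$ stays admissible. Since $|\omega|\le rz^n\|q_0\|_\infty$, **the solution continues as long as the support of $q$ stays bounded.**

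In this section constants depend on $q_0$. For $i\le2<j$ let $\Omega_{ij}=\partial_ju_i-\partial_iu_j=x_ix_j\omega/(rz)$. Then
$$\partial_t\Omega_{ij}=\partial_i\partial_k(u_ju_k)-\partial_j\partial_k(u_iu_k),\qquad\text{so}\qquad \frac d{dt}\int x_ix_j\Omega_{ij}=\int (u_j^2-u_i^2).$$
Sum over $i,j$, and use conservation of energy and the sign condition. This gives
$$\iint r^2z^{n+1}|\omega|\,dr\,dz\lesssim1+t.\tag{2.1}$$

Fix a point $x\in\mathbb R^d$ with radii $r,z$. For $\delta>0$ put $b=(r+\delta)(z+\delta)^n$. The ball $B(x,\delta)$ has $\gtrsim b\delta^{2-d}$ disjoint images under the symmetry group. So by the energy bound the mean of $u$ over it is $O(\delta^{-1}b^{-1/2})$. Subtracting this mean from the Biot–Savart formula gives
$$|u(x)|\lesssim\delta^{-1}b^{-1/2}+\int_{B(x,\delta)}\frac{|\omega(y)|}{|x-y|^{d-1}}dy.\tag{2.2}$$

Let $\varrho(t)$ be one plus the largest radius of the support up to time $t$. Let $|x|\le\varrho$ and $n\le7$.

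*Case $rz^n\le\varrho^4$.* Choose $\delta$ with $\delta^4b^3=1$. The integral in (2.2) is $O(\delta b)$, so $|u(x)|\lesssim b^{1/4}$. If $\delta\ge\varrho^{-3}$, then $b\le\varrho^4$. Otherwise $b\lesssim rz^n+\delta\varrho^n\lesssim\varrho^4$. Hence $|u(x)|\lesssim\varrho$.

*Case $rz^n>\varrho^4$.* Now $r\ge\varrho^{-3}$, $z\ge1$ and $rz\ge\varrho^{-2}$. Take $\delta=\frac12\min(r,z)$. The first term of (2.2) is $O(\varrho)$. Integrating over the group orbits bounds the second by the planar integral of $|\omega|/\mathrm{distance}$ over a disc of radius $\delta$. By (2.1), this is
$$\lesssim\Big(\sup_{\rm disc}|\omega|\iint_{\rm disc}|\omega|\Big)^{1/2}\lesssim\Big(\frac{1+t}{rz}\Big)^{1/2}\le(1+t)^{1/2}\varrho.$$

Thus $|u|\lesssim(1+t)^{1/2}\varrho$ on the support. Gronwall's inequality bounds $\varrho$ on finite intervals, which proves (a). ∎

From now on $n\ge8$.

## 3. The Biot–Savart law

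Regard functions of $(r,z)$ as $O(4)$-invariant functions of $P\in\mathbb R^4\times(0,\infty)$. Direct computation gives
$$u^z=2f+rf_r,\qquad u^r=-r\Big(f_z+\frac nzf\Big),\qquad -\Big(\Delta_{\mathbb R^5}+\frac nz\partial_z-\frac n{z^2}\Big)f=z^nq.$$
The last equation says that $fy_1/|y|$ is the Newtonian potential of $z^nq\,y_1/|y|$ in $\mathbb R^4\times\mathbb R^{n+1}_y$, where $z=|y|$. Let $\Gamma(X)=(8\pi^2|X|^3)^{-1}$ be the Newtonian kernel of $\mathbb R^5$. Integrating over $S^n$ gives
$$f(P)=\int\mathcal G(P,P')z'^{2n}q(P')\,dP',\qquad \mathcal G=(zz')^{-n/2}\Gamma(P-P')\kappa(\tau),\qquad \tau=\frac{|P-P'|^2}{zz'}.$$
With $\eta$ the chordal distance on $S^n$,
$$\kappa(\tau)=c_n\tau^{3/2}\int_0^\infty\frac{\eta^{n-1}\phi(\eta)\,d\eta}{(\tau+\eta^2)^{(n+3)/2}},\qquad \phi=\Big(1-\frac{\eta^2}2\Big)\Big(1-\frac{\eta^2}4\Big)_+^{(n-2)/2}.$$
Replacing $\phi$ by $1$ would give $\kappa=1$, because the Newtonian kernel of $\mathbb R^{n+5}$ integrates over $\mathbb R^n$ to $\Gamma$. Since $\phi=1+O(\eta^2)$ and $\int\eta^{n-1}\phi=0$,
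$$\kappa=1+O(\tau),\qquad\kappa'=O(1),\qquad|\kappa|+\tau|\kappa'|\lesssim(1+\tau)^{-n/2-1}.\tag{3.1}$$

Put $\bar{\mathcal G}=(zz')^{-n/2}|P-P'|^{-3}(1+\tau)^{-n/2-1}$. Then
$$|\mathcal G|\lesssim\bar{\mathcal G},\qquad|\nabla_P\mathcal G|\lesssim\Big(\frac1{|P-P'|}+\frac1z\Big)\bar{\mathcal G},\qquad|(\partial_z+\partial_{z'})\mathcal G|\lesssim\Big(\frac1z+\frac1{z'}\Big)\bar{\mathcal G}.\tag{3.2}$$
We have $1+\tau\gtrsim z/z'+z'/z$, and hence also $1+\tau\gtrsim|P-P'|/z$. Therefore
$$z'^n\bar{\mathcal G}\lesssim|P-P'|^{-3},\qquad z'^n\big(|\nabla_P\mathcal G|+\bar{\mathcal G}/z\big)\lesssim|P-P'|^{-4}.\tag{3.3}$$
In particular $|u|+|f|+r|f_r|\lesssim\mathcal U[z^nq]$, where
$$\mathcal U[p](P)=\int\big(|P-P'|^{-3}+r|P-P'|^{-4}\big)|p(P')|\,dP'.$$

**Lemma 1.** *Let $p$ be $O(4)$-invariant on $\mathbb R^5$, with $|p|\le1$.*

*(i) $\mathcal U[p]\lesssim\|p\|_1^{2/5}$.*

*(ii) Suppose $p$ is supported in $\frac12\le|P|\le2$, and let $b(\vartheta)=\int|p(\xi\vartheta)|\,d\xi$. Then $\mathcal U[p]\lesssim\|b\|_{L^2(S^4)}^{2/3}$ on that shell.*

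*Proof.* Let $\Delta$ denote distance in the $(r,z)$-plane. Integrating over $S^3$ in the region $|P-P'|<r/2$ gives
$$\mathcal U[p]\lesssim\int\frac{|p|\,dP'}{|P-P'|^3}+r\iint_{\Delta<r/2}\frac{|p|}{\Delta}\,dr'dz'.$$
For (i), rearrangement bounds the first term by $C\|p\|_1^{2/5}$. It bounds the second by $C\min\{r^2,(\|p\|_1/r)^{1/2}\}\le C\|p\|_1^{2/5}$.

For (ii), split each integral at distance $\ell$ and apply Cauchy–Schwarz in the angle to the outer part. The two terms are $\lesssim\ell^2+\|b\|_2/\ell$ and $\lesssim r\ell+\|b\|_2(r\ell)^{-1/2}$. Optimize $\ell$ in each. ∎

## 4. The linearized Hill vortex

Write $X=(X',x)\in\mathbb R^4\times\mathbb R$ and
$$\rho=|X'|,\qquad\xi=|X|,\qquad\vartheta=X/\xi,\qquad\mu=x/\xi.$$
Let $e$ be the unit vector in the $x$ direction and $\mathbb B$ the unit ball. Functions of $\mu$ are regarded as functions on $S^4$, with pairing $\langle\cdot,\cdot\rangle$. The surface measure is a multiple of $(1-\mu^2)d\mu$. Define
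$$B\varphi=\partial_\mu\big((1-\mu^2)\varphi\big),\qquad S\varphi(\vartheta)=\int_{S^4}\Gamma(\vartheta-\vartheta')\varphi(\vartheta')\,d\vartheta',\qquad A=B(1-5S)-\Pi,$$
where $\Pi$ is the orthogonal projection onto $\mathrm{span}\{1,\mu\}$. The operator $B$ is skew for the pairing. It can be written as $B=\mathbf t\cdot\nabla-2\mu$, where $\mathbf t=\xi e-\mu X$ and $|\mathbf t|=\rho$.

The Gegenbauer polynomials $C_k=C_k^{3/2}$, with $C_{-1}=0$, satisfy $\|C_k\|_2^2\asymp k+1$ and
$$SC_k=\frac{C_k}{2k+3},\quad BC_k=\frac{(k+1)(k+2)}{2k+3}(C_{k-1}-C_{k+1}),\quad \mu C_k=\frac{(k+1)C_{k+1}+(k+2)C_{k-1}}{2k+3}.$$
Hence
$$B(1-5S)C_k=m_k(C_{k-1}-C_{k+1}),\qquad m_k=\frac{2(k-1)(k+1)(k+2)}{(2k+3)^2}.\tag{4.1}$$

Let $\mathcal X$ be the space of functions of $\mu$ in $L^2(S^4,\varpi\,d\vartheta)$, where $\varpi=\big(\frac{1+\mu}{1-\mu}\big)^{3/2}$. Its dual $\mathcal X^*$ has weight $1/\varpi$. Both spaces contain the bounded functions and embed in $L^1$.

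In the variable $\operatorname{artanh}\mu$, the operator $B$ acts on $(1-\mu^2)\varphi$ as differentiation, and $\mathcal X$ becomes $L^2(\mathbb R)$ with weight $e^{3\operatorname{artanh}\mu}$. So $B$, on its maximal domain, generates a group with $\|e^{sB}\|_{\mathcal X}=e^{-3s/2}$. Its adjoint is $-B$ on the maximal domain in $\mathcal X^*$, with core $C_c^\infty(-1,1)$.

**Lemma 2.** *$A-B$ is bounded on $\mathcal X$, and $\|e^{sA}\|_{\mathcal X}\lesssim e^{-\beta_0s}$ for some $\beta_0>0$ and all $s\ge0$.*

*Proof.* **Step 1: reduction to eigenvalues.** At the poles $\varpi$ behaves like $\mathrm{dist}^{\pm3}$, so it is an $A_2$ weight on $S^4$. Hence the order-zero pseudodifferential operator $\nabla S$ and the maximal operator are bounded on $L^2(\varpi)$ [18, Ch. V].

The operator $S$ is compact there. Indeed, the part of its kernel within distance $\ell$ of the diagonal is dominated by $C\ell$ times the maximal operator, and the remainder can be taken continuous.

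Since $\mathbf t$ vanishes at the poles, $\mathbf t\cdot\nabla S$ is a norm limit of operators $\chi\mathbf t\cdot\nabla S$, where the cutoff $\chi$ vanishes near the poles. Up to a smooth kernel, we may insert a second such cutoff on the right. Conjugating by $\varpi^{1/2}$ then gives an order-zero operator with imaginary principal symbol. Its symmetric part has order $-1$, and so is compact.

Thus $A$ is the sum of $B$, a bounded skew-adjoint operator on $\mathcal X$, and a compact operator. The first two together generate a semigroup of norm at most $e^{-3s/2}$. A compact perturbation of an exponentially stable generator generates a quasi-compact semigroup. Such a semigroup is exponentially stable if its generator has no eigenvalue with nonnegative real part [19, §V.3].

**Step 2: there is no such eigenvalue.** Suppose $A\varphi=\lambda\varphi$ with $\operatorname{Re}\lambda\ge0$. Let $\varphi_k$ be the Gegenbauer coefficients of $\varphi$, and put $y_k=m_k\varphi_k$. By (4.1),
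$$y_1=0,\qquad y_{k+1}-y_{k-1}=\lambda y_k/m_k\quad(k\ge2).$$
If $y_2=0$, then $\varphi_k=0$ for all $k\ge2$. The remaining equations $(\lambda+1)\varphi_0=0$ and $(\lambda+1)\varphi_1=-m_0\varphi_0$ give $\varphi=0$.

Otherwise $N_k=|y_k|^2+|y_{k+1}|^2$ is positive for all $k\ge1$. Put $p_k=y_{k+1}\bar y_k$. The recurrence gives
$$\operatorname{Re}p_k=\operatorname{Re}\lambda\sum_{i=2}^k\frac{|y_i|^2}{m_i}\ge0,\qquad N_k-N_{k-1}=\frac{\operatorname{Re}[\lambda(\bar p_k+p_{k-1})]}{m_k}\ge\frac{\operatorname{Im}\lambda\,\operatorname{Im}(p_k-p_{k-1})}{m_k}.$$
For large $k$, the quantity $\tilde N_k=N_k-\operatorname{Im}\lambda\operatorname{Im}p_k/m_k$ is comparable to $N_k$ and satisfies $\tilde N_k\ge(1-Ck^{-2})\tilde N_{k-1}$. Hence $\liminf N_k>0$.

By the recurrence and the formula for $\mu C_k$, the $k$th coefficient of $(1+\mu)\varphi$ is
$$m_k^{-1}\big(y_k+y_{k+1}+O(N_k^{1/2}/k)\big).$$
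Since $|y_k+y_{k+1}|^2\ge N_k$, its modulus is $\gtrsim1/k$ for large $k$. Thus $(1+\mu)\varphi\notin L^2(S^4)$. This contradicts $\varphi\in\mathcal X$, because $(1+\mu)^2\lesssim\varpi$. ∎

Set $j=4n/63$. The next function describes the shape of the eroding vortex.

**Lemma 3.** *There is $h\in D(A)$ with $Ah=-jC_2$ and $\langle h,1\rangle=0$. It is smooth on $(-1,1]$, and*
$$|h^{(i)}|\lesssim_i(1+\mu)^{-1-i},\qquad\lim_{\mu\to-1}(1+\mu)h=j>0.$$

*Proof.* Define
$$h=3j\mu+j\int_0^1\Big(\frac{25}{12t^2}-\frac14+\frac t6\Big)\Big[(1+2t\mu+t^2)^{-3/2}-1+3t\mu\Big]dt.$$
The square bracket equals $\sum_{k\ge2}(-t)^kC_k$. The bounds and the limit follow from $1+2t\mu+t^2=(1-t)^2+2t(1+\mu)$, since the first factor equals $2$ at $t=1$. In particular $h\in\mathcal X$.

Since
$$\frac1{m_k}=\frac{25}{12(k-1)}-\frac1{4(k+1)}+\frac1{6(k+2)},$$
the coefficients of $h$ satisfy $h_0=0$, $h_1=j$ and $m_kh_k=(-1)^kj$ for $k\ge2$. By (4.1), $Ah=-jC_2$ when tested against polynomials. By $C^1$ approximation this holds in distributions, so $h\in D(A)$. ∎

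## 5. Initial data and bootstrap

### Rescaling

For positive functions $a(t),R(t)$, put
$$P=(aX',R+ax),\quad\varepsilon=\frac aR,\quad Z=1+\varepsilon x,\quad\frac{ds}{dt}=\frac{aR^n}5,\quad f=\frac{a^2R^n}5g,\quad c=\frac{R_s}a,\quad\lambda=-\frac{a_s}a.$$
Then $D_sq:=q_s+w\cdot\nabla q=0$, where
$$w=\mathcal V[g]-\frac{n\varepsilon g}ZX'-ce+\lambda X,\qquad\mathcal V[g]=-g_xX'+(2g+\rho g_\rho)e,\tag{5.1}$$
$$g(X)=5\int\Gamma(X-Y)\Theta(X,Y)q(Y)\,dY,\qquad\Theta=Z_X^{-n/2}Z_Y^{3n/2}\kappa\Big(\frac{\varepsilon^2|X-Y|^2}{Z_XZ_Y}\Big).\tag{5.2}$$
We write $w^\xi=w\cdot\nabla\xi$ and $w^\mu=w\cdot\nabla\mu$. Note that $\mathcal V[g]^\xi=-Bg$.

Hill's vortex corresponds to $G_0=5\Gamma*\mathbf 1_{\mathbb B}=\frac13+F$, where
$$F=\tfrac12(1-\xi^2)\quad(\xi\le1),\qquad F=\tfrac13(\xi^{-3}-1)\quad(\xi\ge1).$$
Its velocity in the moving frame is $w_0=\mathcal V[F]=\mathcal V[G_0]-\frac23e$. It satisfies
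$$w_0^\xi=2\mu F,\qquad w_0^\mu=(1-\mu^2)\frac{2F+\xi F'}\xi,\qquad w_0\cdot\nabla\Psi=0\quad\text{for }\Psi=\rho^2F.\tag{5.3}$$

Fix a smooth cutoff $0\le\chi(\xi)\le1$, equal to $1$ on $[\frac12,2]$ and supported in $(\frac14,3)$. Put
$$\nu(s,\mu)=\int(q-\mathbf 1_{\mathbb B})\chi\,\xi^2d\xi,\qquad\Pi\nu=\nu_0+\nu_1\mu.$$
We *define* $a$ and $R$ by
$$c=\tfrac23+\nu_1,\qquad\lambda=\tfrac{2n}7\varepsilon-\nu_0,\qquad R(0)=1,\qquad a(0)=\varepsilon_0.\tag{5.4}$$
Given the Euler solution, this is an ordinary differential equation in $t$ with smooth right-hand side.

### Initial data

Set
$$\Lambda=\varepsilon^{-3/10},\qquad L=\log\frac1\varepsilon,\qquad H=\frac\varepsilon{1+\mu+\varepsilon},\qquad\Phi=\frac{\xi^2-1}2-\varepsilon h(\mu),$$
with $\Phi=-\infty$ on the closed negative $x$-axis. Take **any** smooth $O(4)$-invariant $q_0$ with values in $[0,1]$ such that, for $\varepsilon=\varepsilon_0$,
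$$q_0=1\ \text{ on }\{\Phi\le-\varepsilon^2,\ x\ge-\Lambda\},\qquad q_0=0\ \text{ on }\{\Phi\ge\varepsilon^2\}\cup\{x\le-2\Lambda\}.\tag{5.5}$$
For small $\varepsilon_0$ these two sets are closed and disjoint, so such a $q_0$ exists. It is admissible. We show that all these data blow up when $\varepsilon_0$ is small.

### Bootstrap hypotheses

Fix $K=100\big(1+\sup(1+\mu)|h|+\sup(-h)_+\big)$, and put
$$\mathcal A=\mathcal A_K=\{x\ge-\Lambda,\quad\xi\ge1-K\varepsilon,\quad(1+\mu)(\xi^2-1)\le K\varepsilon\}.$$
From here on, implicit constants may depend on $n$ and $K$, but not on time or $\varepsilon_0$. The symbol $o(1)$ denotes a quantity that tends to zero with $\varepsilon_0$, uniformly in time.

The set $\mathcal A$ is a thin shell with a thin tail:
$$|\xi-1|\lesssim H\ \text{ on }\mathcal A\cap\{\xi\le4\},\qquad\rho^2\lesssim\varepsilon\ \text{ and }\ H\asymp1\ \text{ on }\mathcal A\cap\{\xi\ge2\}.\tag{5.6}$$

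Let $\zeta$ be a fixed smooth nonincreasing function of $x/\Lambda$, equal to $1$ for $x\le-\Lambda$ and to $0$ for $x\ge-\Lambda/2$. We measure the distant wake, in physical variables, by
$$J=\int z^{4n/7}\zeta\,dI,\qquad dI=z^{2n}q\,dP.$$
The hypotheses are:

- **(B1)** In $\{x\ge-\Lambda\}$, $q=\mathbf 1_{\mathbb B}$ outside $\mathcal A_K$.
- **(B2)** $\frac12\le aR^{3n/7}/\varepsilon_0\le2$ and $\varepsilon\le2\varepsilon_0$.
- **(B3)** $J\le\varepsilon_0^{5.9}$, and $z\ge\frac12$ on the support of $q$.

Initially (B1) holds with $K/2$, and $J(0)\lesssim\varepsilon_0^7\Lambda(0)\le\varepsilon_0^6$. The other bounds hold strictly. In Sections 6–9 we work on an initial time interval on which (B1)–(B3) hold, and improve each of them.

By (B1), $|\nu|\lesssim H$. Hence $c=\frac23+O(\varepsilon)$, $\lambda=O(\varepsilon)$ and $|\varepsilon_s|\lesssim\varepsilon^2$. In particular $R$ increases, and
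$$\varepsilon\asymp\varepsilon_0R^{-1-3n/7},\qquad ds\asymp\frac{dR}{\varepsilon R},\qquad R_t\asymp U:=a^2R^n\asymp\varepsilon_0^2R^{n/7}.\tag{5.7}$$

## 6. The wake and the velocity field

**Lemma 4.** *We have $J\lesssim\varepsilon_0^6$, and $z\ge\frac34$ on the support of $q$. Also $\|u\|_\infty\lesssim U$. Trajectories cross the plane $x=-\Lambda$ only in the direction of decreasing $x+\Lambda$.*

*Proof.* Split $q=q_1+q_2$, where $q_2=q\mathbf 1_{x<-\Lambda/4}$, and split $f$ and $I$ accordingly. Let $\mathcal N=a^5R^{18n/7}\asymp\varepsilon_0^6/a$. By (5.6),
$$\int_{x\ge-\Lambda}z^{4n/7}dI_2\lesssim\mathcal N\varepsilon^2\Lambda\lesssim\varepsilon_0^6.\tag{6.1}$$
Hence $\int z^{18n/7}q_2\,dP\lesssim\varepsilon_0^{5.9}$. Apply Lemma 1(i) on the slabs $z\asymp2^i$, $i\ge-1$. The factors $2^{in}2^{-36in/35}$ are summable, so
$$\mathcal U[z^nq_2]\lesssim\varepsilon_0^{2.36}.\tag{6.2}$$

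The function $q_1$ has rescaled mass $O(1)$ and is supported in $\rho\le2$. So $\mathcal U[z^nq_1]\lesssim U$ everywhere, which gives $\|u\|_\infty\lesssim U$. On $\{x\le-\Lambda/2\}$ we get
$$\mathcal U[z^nq]\lesssim V:=U\Lambda^{-3}+\varepsilon_0^{2.36},\qquad|\partial_zf_1|\lesssim\Lambda^{-4}\frac{ds}{dt}.$$
By (5.7) and $n>7$,
$$V/U=o(1),\qquad\int V\,dt=o(1),\qquad\int\Lambda^{-4}ds\asymp\int\varepsilon^{1/5}\frac{dR}R=o(1).\tag{6.3}$$
It follows that $D_s(x+\Lambda)=-\frac23+o(1)$ on the plane $x=-\Lambda$. It also follows that a particle moves a total physical distance $o(1)$ while it is in $\{x\le-\Lambda/2\}$. Since $z\ge0.9$ on the initial support and on $\{x\ge-\Lambda/2\}$, we get $z\ge\frac34$.

It remains to bound $J$. The measure $dI$ is $r^2z^n$ times a transported measure, and
$$D_t\log(r^2z^n)=-2f_z+nrf_r/z.$$
With $E=z^{4n/7}\zeta$, this gives
$$J_t=\int\big(D_tE-2Ef_z+nErf_r/z\big)\,dI.$$
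We have $|D_s\zeta|\lesssim1/\Lambda$. So by (6.1), the term in which $D_t$ falls on $\zeta$ is $O(\mathcal N\varepsilon^2ds/dt)$. All other terms, except the one containing $\partial_zf_2$, are $O\big((V+\Lambda^{-4}ds/dt)J\big)$.

By symmetry of $\mathcal G$, the remaining term equals
$$-\iint(E\,\partial_z\mathcal G+E'\,\partial_{z'}\mathcal G)\,dI_2\,dI_2',$$
where primes denote evaluation at $P'$. We may assume $z\ge z'$, so that $\zeta\le\zeta'$. Write the integrand as $(E-E')\partial_z\mathcal G+E'(\partial_z+\partial_{z'})\mathcal G$, and use
$$E-E'=\zeta\,(z^{4n/7}-z'^{4n/7})+z'^{4n/7}(\zeta-\zeta').$$
By (3.2) and $z'\ge\frac12$, the integrand is
$$O\Big(\Big(E+E'+\frac{z^{4n/7}\mathbf 1_{x\ge-\Lambda}}{a\Lambda}\Big)\bar{\mathcal G}\Big).$$
By (3.3) and (6.2), $\int\bar{\mathcal G}\,dI_2\lesssim V$ in either variable. Using (6.1) again, we conclude that
$$J_t\lesssim\Big(V+\Lambda^{-4}\frac{ds}{dt}\Big)J+\mathcal N\varepsilon^2\frac{ds}{dt}.$$
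Finally $\int\mathcal N\varepsilon^2ds\asymp\varepsilon_0^6\int R^{-2}dR\le\varepsilon_0^6$. Gronwall's inequality and (6.3) finish the proof. ∎

Now split $q=\mathbf 1_{\mathbb B}+p+q_\infty$, where $q_\infty=q\mathbf 1_{x<-\Lambda}$. By (B1), $|p|\le\mathbf 1_{\mathcal A}$. Split $g=g_{\mathbb B}+g_p+g_\infty$ accordingly.

**The ball.** By (3.1), for bounded $X$ and $Y=(Y',y)$ we have $\Theta=1+\frac{n\varepsilon}2(3y-x)+O_{C^1}(\varepsilon^2)$. The potential $5\Gamma*(x\mathbf 1_{\mathbb B})$ equals $x(\frac12-\frac5{14}\xi^2)$ inside the ball and $x/(7\xi^5)$ outside. So on bounded sets
$$g_{\mathbb B}=G_0+\varepsilon G_1+O_{C^1}(\varepsilon^2),\qquad G_1\in C^{1,1},\qquad G_1|_{S^4}=\frac n2\Big(\frac37-\frac13\Big)\mu=\frac{n\mu}{21}.\tag{6.4}$$
On all of $\mathcal A$, similarly, $g_{\mathbb B}=G_0+O_{C^1}(\varepsilon)$.

**The distant wake.** By (B3), (5.7) and $3n/(3n+7)\ge24/31$,
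$$\int Z^{18n/7}q_\infty\,dX\le J/\mathcal N\lesssim\varepsilon_0^{0.9}R^{-3n/7}\lesssim\varepsilon^{0.77}.$$
Let $X\in\mathcal A$. By (3.1), the kernel in (5.2) and its gradient are $\lesssim Z_Y^{2n+1}(|X-Y|^{-3}+|X-Y|^{-4})$ on the support of $q_\infty$.

Sources with $Z_Y\le\frac12$ are at distance $\gtrsim1/\varepsilon$ and satisfy $Z_Y^{-4n/7}\lesssim R^{4n/7}\lesssim\varepsilon^{-4/3}$. They contribute $O(\varepsilon^{5/3})$. The other sources have mass $O(\varepsilon^{0.77})$ and are at distance at least $x+\Lambda$. Using rearrangement for distances below $1$, we get
$$|g_\infty|+|\nabla g_\infty|\lesssim\begin{cases}\varepsilon^{5/3}&\text{on }\mathcal A\cap\{\xi\le3\},\\ \varepsilon^{5/3}+\varepsilon^{0.15}(1+x+\Lambda)^{-3}&\text{on }\mathcal A.\end{cases}\tag{6.5}$$
The first line uses $\varepsilon^{0.77}\Lambda^{-3}=\varepsilon^{1.67}$.

**The thin part.** We claim that
$$|\nabla g_p|\lesssim\min\{\varepsilon^{1/3},LH\}\quad\text{and}\quad|g_p|\lesssim(\varepsilon H)^{1/2}\lesssim H\qquad\text{on }\mathcal A,\tag{6.6}$$
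$$g_p=5S\nu+O(LH^2)\qquad\text{on }S^4.\tag{6.7}$$
For (6.6) it suffices to bound $\int_{\mathcal A}|X-Y|^{-4}dY$ and $\int_{\mathcal A}|X-Y|^{-3}dY$. The integral of $H$ over any spherical cap of radius $\ell$ is $O(\varepsilon\ell^2)$. With (5.6) this gives $|\mathcal A\cap B(X,\ell)|\lesssim\min\{\ell^5,\varepsilon\ell^2\}$. So the two integrals are $O(\varepsilon^{1/3})$ and $O(\varepsilon^{2/3})$, which settles the case $\xi\ge3$.

For $\xi\le3$, the sources with $|Y|\ge4$ contribute $O(\varepsilon^2)$. For the others write $Y=\xi'\vartheta'$, and put
$$\eta=|\vartheta-\vartheta'|,\qquad \eta_0=(1+\mu+\varepsilon)^{1/2},\qquad H'=H(\vartheta').$$
Then $|X-Y|\gtrsim\eta+|\xi-\xi'|$. Where $\eta\le\eta_0/2$ we have $H'\asymp H$. This region contributes $\lesssim\int_0^2\min\{1,H/\eta\}\,d\eta\lesssim LH$ to the first integral and $\lesssim H\eta_0$ to the second. By the cap bound, the region $\eta>\eta_0/2$ contributes $O(\varepsilon/\eta_0^2)$ and $O(\varepsilon/\eta_0)$. This proves (6.6).

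For (6.7), discarding $(1-\chi)p$ and replacing $\Theta$ by $1$ costs $O(\varepsilon H)$. Next,
$$|\xi'^2\Gamma(\vartheta-\xi'\vartheta')-\Gamma(\vartheta-\vartheta')|\lesssim\min\{\eta^{-3},H'\eta^{-4}\}.$$
Multiply by $H'$ and integrate over the same two regions, using $\int_{S^4}H^2\lesssim\varepsilon^2L$. Each contributes $O(LH^2)$, which proves (6.7).

**The total field.** Write $w-w_0=\alpha X'+\beta e$. Insert (6.4)–(6.6) in (5.1), and use $\rho\lesssim\eta_0$ for $\xi\le3$. This gives
$$|\alpha|\lesssim\min\{\varepsilon^{1/3},LH\},\qquad|\beta|\lesssim L(\varepsilon H)^{1/2}\qquad\text{on }\mathcal A\cap\{\xi\le3\},\tag{6.8}$$
$$|\alpha|+|\beta|\lesssim\varepsilon^{1/3}+\varepsilon^{0.15}(1+x+\Lambda)^{-3}\qquad\text{on }\mathcal A\cap\{\xi\ge3\}.\tag{6.9}$$
Since $(w-w_0)^\mu=(1-\mu^2)(\beta/\xi-\alpha\mu)$, (5.3) also gives
$$w^\mu=-(1-\mu^2)\big(1+O(LH)\big)\qquad\text{on }\mathcal A\cap\{\xi\le3\}.\tag{6.10}$$

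## 7. The shape of the vortex in a weak norm

Let $\sigma=\chi\,(q-\mathbf 1_{\Phi<0})$. It is supported in $\mathcal A$.

**Lemma 5.** *For Lipschitz functions $\psi$ on $S^4$ and $\varphi$ on $\mathbb R^5$,*
$$|\langle\nu-\varepsilon h,\psi\rangle|\lesssim\varepsilon^{5/3}\|\psi\|_{W^{1,\infty}},\qquad\Big|\int\sigma\varphi\,dX\Big|\lesssim\varepsilon^{5/3}\|\varphi\|_{W^{1,\infty}}.$$

*Proof.* Let $\operatorname{div}_3$ denote divergence with respect to $\rho\,d\rho\,dx=\xi^2d\xi\,d\mu$. Incompressibility and $\|u\|_\infty\lesssim U$ give $\operatorname{div}_3w=O(\varepsilon)$ for $\xi\le3$. There
$$p_s+\operatorname{div}_3(pw)=p\operatorname{div}_3w+w^\xi\delta_{\xi=1}.$$
Integrating against $\chi\xi^2d\xi$ gives
$$\nu_s+\partial_\mu\int\chi p\,w^\mu\xi^2d\xi=w^\xi|_{\xi=1}+\int p\,(\chi\operatorname{div}_3w+\chi'w^\xi)\,\xi^2d\xi.$$
By (6.10), the first integral is $-(1-\mu^2)(\nu+O(LH^2))$. By (5.6), the last integral is $O(H^2)$.

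On $S^4$ we have $w^\xi=-Bg-n\varepsilon(1-\mu^2)g/Z-c\mu+\lambda$. By (6.4), (6.5) and (6.7),
$$g=\tfrac13+\tfrac{n\varepsilon}{21}\mu+5S\nu+O(LH^2+\varepsilon^{5/3}).$$
With (5.4), the explicit terms of order $\varepsilon$ in $w^\xi$ add up to $\varepsilon$ times
$$-\frac n{21}B\mu-\frac n3(1-\mu^2)+\frac{2n}7=\frac{2n}{21}(5\mu^2-1)=jC_2.\tag{7.1}$$
Now $\|H^2\|_{\mathcal X}\lesssim\varepsilon^{7/4}$, $Ah=-jC_2$ and $|\varepsilon_s|\lesssim\varepsilon^2$. So $\tilde\nu=\nu-\varepsilon h$ satisfies, in distributions,
$$\tilde\nu_s=A\tilde\nu+Be_1+e_2,\qquad\|e_1\|_{\mathcal X}+\|e_2\|_{\mathcal X}\lesssim\varepsilon^{5/3}.\tag{7.2}$$

Put $p_*=\mathbf 1_{\Phi<0}-\mathbf 1_{\mathbb B}$ and $\nu_*=\int\chi p_*\xi^2d\xi$. Then $|\nu_*-\varepsilon h|\lesssim H^2+\varepsilon|h|\mathbf 1_{1+\mu\le K\varepsilon}$, so
$$\|\nu_*-\varepsilon h\|_{\mathcal X}\lesssim\varepsilon^{7/4}.\tag{7.3}$$
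By (5.5), $\nu-\nu_*=O(\varepsilon_0^2)$ initially. Hence $\|\tilde\nu(0)\|_{\mathcal X}\lesssim\varepsilon_0^{7/4}$.

By averaging over $O(4)$ we may assume $\psi=\psi(\mu)$. Since $C_c^\infty(-1,1)$ is a core for $A^*$, we may test (7.2) on $[0,s]$ with $\psi(s')=e^{(s-s')A^*}\psi$. The semigroup commutes with $A^*$, and $A^*+B$ is bounded. So Lemma 2 gives
$$\|\psi(s')\|_{\mathcal X^*}+\|B\psi(s')\|_{\mathcal X^*}\lesssim e^{-\beta_0(s-s')}\|\psi\|_{W^{1,\infty}}.$$
Since $\varepsilon(s')\le\varepsilon(s)e^{C\varepsilon_0(s-s')}$, the first estimate follows.

For the second, note that
$$\int\sigma\varphi\,dX=\langle\nu-\nu_*,\varphi|_{S^4}\rangle+O\Big(\|\varphi\|_{W^{1,\infty}}\int_{S^4}H^2\Big),$$
and use the first estimate and (7.3). ∎

Since $\langle h,1\rangle=0$, Lemma 5 gives $\nu_0=O(\varepsilon^{5/3})$. Therefore
$$\frac d{ds}\log(aR^{3n/7})=\nu_0+\frac{3n}7\varepsilon\nu_1=O(\varepsilon^{5/3}).$$
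By (5.7), $\int\varepsilon^{5/3}ds\lesssim\varepsilon_0^{2/3}$. This improves (B2) to
$$aR^{3n/7}=(1+o(1))\varepsilon_0.\tag{7.4}$$

## 8. A pointwise estimate for the normal velocity

The vortex erodes at a speed of order $\varepsilon$. To keep outside fluid from entering it, we need the error in the normal velocity to be $o(\varepsilon)$ pointwise.

**Lemma 6.** *On $\mathcal A\cap\{1+\mu\ge L^{-6}\}$ we have $D_s\Phi=-2\mu\Phi+O(\varepsilon^{1.1})$.*

*Proof.* Let $\delta=\varepsilon^\gamma$, where $0<\gamma\le1/200$ is fixed below. In Step 1, "negligible" means $O(\delta^{-C_0}\varepsilon^{5/3})$ for a sufficiently large exponent $C_0$ that does not depend on $\gamma$.

**Step 1: the equation for $\Phi$.** Let $X\in\mathcal A$ with $1+\mu\ge\delta$, so that $|\xi-1|\lesssim\varepsilon/\delta$. By Section 6, up to an error whose value and gradient at $X$ are negligible,
$$g=G_0+\varepsilon G_1+5\Gamma*(\chi p_*)+5\Gamma*\sigma.$$

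We claim that $B(\Gamma*\chi p_*)(X)-\varepsilon BSh(\mu)$ is negligible. Take a cutoff $\chi_1(\mu)$ equal to $0$ for $1+\mu\le\delta/4$ and to $1$ for $1+\mu\ge\delta/2$.

For the source $(1-\chi_1)\chi p_*$, the kernel is smooth at scale $\delta$. Moving the source and $X$ radially to the sphere has negligible cost, because $\int H^2\lesssim\varepsilon^2L$. Then (7.3) lets us replace $\nu_*$ by $\varepsilon h$.

For the source $\chi_1p_*$, write $B=\sum_{i\le4}(X_i/\xi)\mathcal R_i-2\mu$. The rotation fields $\mathcal R_i=X_i\partial_x-x\partial_i$ commute with $\Gamma*$ and with $S$. With $\Xi=(1+2\varepsilon h)^{1/2}$,
$$\mathcal R_i(\chi_1p_*)=(\mathcal R_i\chi_1)p_*+\chi_1(\mathcal R_i\Xi)\,\delta_{\xi=\Xi}.$$
This measure lies within $O(\varepsilon/\delta)$ of the sphere, and its total variation per unit solid angle is $O(\delta^{-C}\varepsilon)$. Its radial projection has density $\varepsilon\mathcal R_i(\chi_1h)+O(\delta^{-C}\varepsilon^2)$. Moving it and $X$ to the sphere changes its potential by
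$$\lesssim\delta^{-C}\varepsilon\int_{S^4}\min\{\eta^{-3},\delta^{-1}\varepsilon\eta^{-4}\}\,d\vartheta'\lesssim\delta^{-C-1}\varepsilon^2L.$$
The same argument applies to $\chi_1p_*$ itself. This proves the claim.

Now $D_s\Phi=\xi w^\xi-\varepsilon h'w^\mu-\varepsilon_sh$. By (5.3) and (6.10), up to negligible errors,
$$\xi w_0^\xi=-2\mu\Phi-2\mu\varepsilon h,\qquad-\varepsilon h'w^\mu=\varepsilon(1-\mu^2)h'.$$
By Lemma 5, $\Pi\nu=\varepsilon\Pi h+O(\varepsilon^{5/3})$. Using the claim and (7.1), the explicit terms of order $\varepsilon$ add up to
$$\varepsilon(Bh-5BSh-\Pi h+jC_2)=0.$$

Let $\Gamma_\delta$ be $\Gamma$ times a smooth radial cutoff to the ball of radius $\delta^2$. By Lemma 5, $(\Gamma-\Gamma_\delta)*\sigma$ and its gradient are negligible. Fix $\gamma$ with $C_0\gamma\le1/200$. We have shown that
$$D_s\Phi=-2\mu\Phi-5B(\Gamma_\delta*\sigma)+O(\varepsilon^{1.66})\qquad\text{on }\mathcal A\cap\{1+\mu\ge\delta\}.\tag{8.1}$$

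**Step 2: a decaying functional.** Let $M=10/\gamma$. Let $\chi_2$ be a smooth cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$W=\frac{(1+\mu)^M}{(1-\mu+\varepsilon)^\gamma}\,\chi_2\Big(\frac{1+\mu}\delta\Big),\qquad Q=\int W\Phi\sigma\,dX,\qquad b(\vartheta)=\int|\sigma|\,d\xi.$$
Note that $\Phi\sigma=\chi\,(q\Phi_++(1-q)\Phi_-)\ge0$. Since $|\sigma|\le1$ and $\partial_\xi\Phi=\xi$, rearrangement on each ray gives
$$\int_{S^4}Wb^2\lesssim Q,\qquad\text{and hence}\qquad\int W|\sigma|\,dX\lesssim Q^{1/2}.\tag{8.2}$$
Where $W\ne0$, the support of $\sigma$ lies in the interior of $\{\chi=1\}$. So $D_s(\Phi\sigma)=\sigma D_s\Phi$ there. By (8.1),
$$Q_s=\int\big(D_sW+W(\operatorname{div}_{\mathbb R^5}w-2\mu)\big)\Phi\sigma-5\int W\sigma\,B(\Gamma_\delta*\sigma)+O(\varepsilon^{1.66}Q^{1/2}).$$

Consider the first integral. On the support of its integrand,
$$\operatorname{div}_{\mathbb R^5}w=\operatorname{div}_3w+2(\alpha-F_x)=2\mu+o(1).$$
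Where $1+\mu\ge2\delta$, (6.10) gives
$$D_s\log W=-(1+o(1))\Big(M(1-\mu)+\frac{\gamma(1-\mu^2)}{1-\mu+\varepsilon}\Big)+O(\varepsilon).$$
This is at most $-\gamma/2$ unless $1-\mu\le\varepsilon$. That cap has area $O(\varepsilon^2)$, and over it $|\Phi|+|\xi-1|\lesssim\varepsilon$ on $\mathcal A$. So it contributes $O(\varepsilon^{4-\gamma})$, both to $Q$ and to the integral. Where $1+\mu\le2\delta$, both $W$ and $D_sW$ are $O(\varepsilon^8)$. Hence the first integral is at most $-\frac\gamma3Q+C\varepsilon^{4-\gamma}$.

In the second integral write $B=\mathbf t\cdot\nabla-2\mu$. Symmetrize the gradient term, using that $\nabla\Gamma_\delta$ is odd. Near the sphere,
$$|\nabla(W\mathbf t)|+W\lesssim\varepsilon^{-\gamma}(1+\mu)^M,$$
and $1+\mu$ is comparable at interacting points. So the integral is
$$\lesssim\varepsilon^{-\gamma}\iint_{|\vartheta-\vartheta'|\lesssim\delta^2}\frac{(1+\mu)^{M/2}b(\vartheta)\,(1+\mu')^{M/2}b(\vartheta')}{|\vartheta-\vartheta'|^3}\lesssim\varepsilon^{-\gamma}\delta^2(Q+\varepsilon^8),$$
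by Schur's test and (8.2). Here $\varepsilon^{-\gamma}\delta^2=\delta=o(1)$.

Altogether $Q_s\le-\frac\gamma8Q+C\varepsilon^{3.32}$. By (5.5), $Q(0)\lesssim\varepsilon_0^4$. Since $|\varepsilon_s|\lesssim\varepsilon^2$, it follows that
$$Q\lesssim\varepsilon^{3.32}.$$

**Step 3: conclusion.** If $1+\mu\ge L^{-6}$, the convolution in (8.1) only involves sources with $1+\mu'\ge L^{-6}/2$. There $W\gtrsim L^{-6M}$. Lemma 1(ii), $|\mathbf t|=\rho$ and (8.2) give
$$|B(\Gamma_\delta*\sigma)|\lesssim(L^{6M}Q)^{1/3}\lesssim\varepsilon^{1.1}.\qquad∎$$

## 9. Trajectories

**Lemma 7.** *(B1) holds with $K/2$ in place of $K$.*

*Proof.* Let $\Sigma(s)$ be the closure of $\{0<q<1\}$. It is transported by the flow. Consider a trajectory in $\Sigma$ that lies in $\{x\ge-\Lambda\}$ at a given time. By Lemma 4 it lay there at all earlier times, and hence in $\mathcal A$. Initially it satisfies $|\Phi|\le\varepsilon_0^2$.

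Call $\{1+\mu\ge L^{-6}\}$ the front zone and its complement the rear zone. By (6.10), the trajectory cannot pass from the rear zone to the front zone.

**Front zone.** Put $\varphi=(1+\mu)\Phi$. Here $LH=o(1+\mu)$, so Lemma 6 and (6.10) give
$$D_s\varphi=(1+\mu)\big(-(1+o(1))\varphi+O(\varepsilon^{1.1})\big).$$
Since also $|\varepsilon_s|/\varepsilon=o(1+\mu)$, we get $|\varphi|\lesssim\varepsilon^{1.1}$. Thus $\Phi=o(\varepsilon)$, and the trajectory lies in $\mathcal A_{K/2}$ by the choice of $K$.

**Rear zone.** When the trajectory enters this zone, or initially if it starts there, Lemma 3 gives
$$(1+\mu)(\xi^2-1)=(2j+o(1))\varepsilon.$$
In particular $\xi>1$. For $\xi>1$ we have
$$-3\Psi=(1-\mu^2)(\xi^2-\xi^{-1}),\qquad1\le\frac{\xi^2-\xi^{-1}}{\xi^2-1}\le\frac32.\tag{9.1}$$
So $-\Psi/\varepsilon\in[j,3j]$ at that moment. Follow the trajectory for as long as $-\Psi/\varepsilon\in[j/2,4j]$. During this time $\xi>1$.

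While $\xi\le3$, the rate $D_s\log\rho=x\xi^{-5}+\alpha$ is bounded above by a negative constant. Also $\rho^2\ge3|\Psi|\gtrsim\varepsilon$. So this stage lasts a time $O(L)$, and $\int\rho\,ds\lesssim L^{-3}$ over it.

By (6.9), the sphere $\xi=3$ is crossed outwards, and $D_sx\le-\frac12$ afterwards. So the second stage lasts a time $O(\Lambda)$. Over both stages $\varepsilon$ changes by a factor $1+o(1)$.

By (5.3),
$$D_s\Psi=2\alpha\Psi+\rho^2(w-w_0)\cdot\nabla F.$$
By (6.8) and (6.9),
$$\int|\alpha|\,ds\lesssim\varepsilon^{1/3}(L+\Lambda)+\varepsilon^{0.15}=o(1).$$
In the first stage, (6.8) gives $\rho^2|w-w_0|\lesssim\varepsilon L\rho$, whose integral is $O(\varepsilon L^{-2})$. In the second stage $\rho^2|w-w_0|=o(\varepsilon)$, and $|\nabla F|=\xi^{-4}$ has bounded integral.

Therefore $\Psi/\varepsilon$ changes by only $o(1)$, and $-\Psi/\varepsilon$ never leaves $[j/2,4j]$. By (9.1), $\xi>1$ and $(1+\mu)(\xi^2-1)\le12j\varepsilon$. So the trajectory again lies in $\mathcal A_{K/2}$.

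**Conclusion.** We have shown that $\Sigma\cap\{x\ge-\Lambda\}\subset\mathcal A_{K/2}$. So the continuous function $q$ is identically $0$ or identically $1$ on each of the connected sets
$$\{\xi<1-K\varepsilon/2\},\qquad\{x\ge-\Lambda,\ (1+\mu)(\xi^2-1)>K\varepsilon/2\}.$$
On the first it is $1$, by continuity of $q(s,0)$ in $s$. On the second it is $0$, because that set is unbounded. ∎

## 10. Proof of blow-up

Fix $\varepsilon_0$ so small that all the estimates above hold. Let $[0,T)$ be the maximal interval of physical time on which the smooth solution and $(a,R)$ exist and satisfy (B1)–(B3). Since $R_t\asymp\varepsilon_0^2R^{n/7}$ and $n>7$, we have $T<\infty$.

Suppose that $R$ stays bounded as $t\to T$. By Lemma 4 the velocity stays bounded, and hence so does the support of $q$. The solution then extends smoothly beyond $T$, and so does the solution of (5.4). Lemma 4, (7.4) and Lemma 7 strictly improve (B3), (B2) and (B1). By continuity of the flow and compactness of the support, all three persist slightly beyond $T$. This contradicts maximality.

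Hence $R\to\infty$ as $t\to T$. Integrating $R_t\asymp\varepsilon_0^2R^{n/7}$ gives
$$R\asymp(T-t)^{-7/(n-7)},$$
where constants now depend on $\varepsilon_0$.

Consider the rescaled velocity $5u/U$. By Lemma 1(i), the contribution of $p$ to it is $O(\varepsilon^{2/5})$. By (6.2), the contribution of $q_\infty$ is $O(1/U)$. Both tend to zero. By (6.4), the rescaled velocity therefore converges locally uniformly to Hill's velocity $\mathcal V[G_0]$.

Together with Lemma 4, this gives $\|u\|_\infty\asymp U\asymp R^{n/7}$. Since $q=1$ on $\{\xi\le\frac12\}$, we also have $\|\omega\|_\infty\gtrsim aR^n\asymp R^{4n/7}$. Finally, as $t\to T$ the kinetic energy in $\{\xi\le1\}$ is comparable to
$$U^2a^3R^n=a^7R^{3n}\asymp\varepsilon_0^7.$$
Substituting $n=d-3$ proves (b). ∎
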